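# Oka's principle for holomorphic maps with sprays

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification (2020):* 32Q56, 32E10, 32H02, 32B05

## Introduction

Gromov's form of the Oka principle [Gro], proved in detail by Forstnerič and Prezelj [FP, Theorem 1.2], is the following. *If a holomorphic submersion $h:Z\to X$ onto a Stein manifold admits fibre-dominating sprays locally over $X$, then its holomorphic sections and its continuous sections have the same weak homotopy type.* The spray condition was later weakened to subellipticity [Fo2, Ch. 6] and then to Kusakabe's convex ellipticity, which characterizes the Oka property of submersions [Ku2]. For maps into manifolds, the hypothesis has recently been localized [ADG] and the conclusion improved to a genuine homotopy equivalence [Map]. In all these results $h$ is a submersion, at least over each stratum of the base.

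In this paper we remove that assumption. The space $Z$ may be singular, $h$ is any holomorphic map, and sections may pass through singular and critical points. Two changes are necessary: continuous sections must be replaced by smooth ones, and domination must be understood in the sense of sheaves. For submersions neither change makes a difference.

Three earlier results go beyond submersions. For linear equations the Oka principle follows from Malgrange's flatness theorem [Mal] and Cartan's Theorem B. Forster and Ramspott [FR] treated coherent sheaves of groups, and Leiterer [Lei] deduced that smoothly similar holomorphic matrices are holomorphically similar. Finally, Forstnerič [Fo1, Theorem 2.1] allowed $h$ to branch over a subvariety near which the initial section is *already holomorphic*; see [KLS] for the role of this theorem. Our Theorem 1.2 needs neither a group structure nor holomorphicity near the branch values. We also show in what sense its hypothesis is necessary (Theorems 1.5 and 1.6), and we extend Forstnerič's theorem from one section to families (Theorem 1.7).

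## 1. The results

Let $h:Z\to X$ be a holomorphic map from a second countable complex space to a complex manifold. A section is *smooth* if it is $C^\infty$ in local embeddings of $Z$. We give $\mathrm{Smooth}(X,Z)$ the $C^\infty$ topology. "Near $C$" means on a neighborhood of $C$.

Locally $Z=\{Q(x,w)=0\}\subset X\times\mathbb C^m$ and $h(x,w)=x$, where the components of $Q$ generate the ideal of $Z$. The infinitesimal deformations of a holomorphic section $f$ form the coherent sheaf
$$\mathcal T_f=\ker\big(\partial_wQ(x,f(x)):\mathcal O^m\to\mathcal O^l\big).$$
It is independent of the embedding. For a submersion it is the vertical tangent bundle along $f$.

**1.1 Definition.** *Let $f$ be a holomorphic section near a compact set $C$. A **local spray** over $f$ is a holomorphic map $F$ from a neighborhood of $C\times\{0\}\subset X\times\mathbb C^N$ to $Z$ with $h(F(x,\eta))=x$ and $F(x,0)=f(x)$. It is a **spray** if it is defined for all $\eta\in\mathbb C^N$. It is **dominating** if the derivatives $\partial_{\eta_j}F(\cdot,0)$ generate $\mathcal T_f$ near $C$.*

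*The map $h$ is **unobstructed** if every germ of a holomorphic section has a dominating local spray. It **has sprays** over an open set $U\subset X$ if every holomorphic section near a Stein compactum $C\subset U$ has a dominating spray.*

We write $F(\eta)$ for $x\mapsto F(x,\eta(x))$.

**1.2 Theorem.** *Let $h:Z\to X$ be a holomorphic map from a complex space to a Stein manifold. If $h$ has sprays over a neighborhood of each point of $X$, then the inclusion $\mathrm{Holo}(X,Z)\hookrightarrow\mathrm{Smooth}(X,Z)$ is a weak homotopy equivalence.*

For a submersion, smooth and continuous sections have the same weak homotopy type, and elliptic, subelliptic and convexly elliptic submersions all satisfy the hypothesis. So Theorem 1.2 contains the corresponding theorems over Stein manifolds.

*Example 1.* Let $s:E\to Z|_U$ be a fibre-preserving spray in Gromov's sense. Suppose that its vertical derivative maps $\mathcal O(f^*E)$ onto $\mathcal T_f$ for every local holomorphic section $f$. Then $h$ has sprays over $U$, by Cartan's Theorem A.

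*Example 2.* Let $Z=\{u_1^2+\dots+u_k^2=a(x)\}$, where $\{a=0,\ da=0\}$ has codimension at least $k$ in $X$. The common zeros of a local solution $u$ lie in this set. Hence the relations among the $u_j$ are generated by the trivial ones, and the spray $e^\eta u$ with $\eta\in\mathfrak{so}(k,\mathbb C)$ dominates. For $a=\sum x_j^2$ on $\mathbb C^k$, the section $u=x$ passes through the singular point of $Z$.

**1.3 Corollary.** *Let a complex Lie group $G$ act holomorphically on a complex space, and let $f,g$ be holomorphic maps from a Stein manifold $X$ to this space. The holomorphic solutions $a:X\to G$ of $a\cdot f=g$ include into the smooth solutions by a weak homotopy equivalence.*

*Proof.* The infinitesimal deformations of a solution $a$ are the maps $\xi$ to the Lie algebra such that $\xi(x)$ lies in the isotropy algebra of $f(x)$. Generators $\xi_j$ of this coherent sheaf give the dominating spray $a\exp\sum\eta_j\xi_j$. ♠

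For conjugation of matrices, the existence part is Leiterer's theorem.

Let $P$ be a compact Hausdorff space. As in [FP], a compact set $P_0\subset P$ is *nice* if it is a strong deformation retract of a neighborhood.

**1.4 Theorem.** *Let $X$ be a Stein manifold and $K\subset X$ a compact $\mathcal O(X)$-convex set. Assume that $h$ is unobstructed and has sprays over a neighborhood of each point of $X\setminus K$. Let $a:P\to\mathrm{Smooth}(X,Z)$ be continuous, with all $a_p$ holomorphic on a fixed neighborhood of $K$, and with $a_p$ holomorphic on $X$ for $p$ in a nice set $P_0$. Then there is a homotopy $H_t:P\to\mathrm{Smooth}(X,Z)$ such that*

*(i) $H_0=a$, and $H_1$ takes values in $\mathrm{Holo}(X,Z)$;*

*(ii) the homotopy is fixed on $P_0$;*

*(iii) each $H_t$ is holomorphic near $K$ and as close as desired to $a$ on $K$.*

*Theorem 1.4 implies Theorem 1.2.* Take $K=\emptyset$, let $P$ be a closed ball, and let $P_0$ be its boundary. ♠

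Among unobstructed maps, the spray condition is also necessary once holomorphic parameters are allowed. Put $h_k=h\times\mathrm{id}_{\mathbb C^k}$.

**1.5 Theorem.** *For a holomorphic map $h$ to a complex manifold $X$, the following are equivalent.*

*(a) Each $h_k$ has sprays over a neighborhood of each point.*

*(b) Each $h_k$ is unobstructed and satisfies the conclusion of Theorem 1.4 over every Stein open subset of $X\times\mathbb C^k$.*

*(c) Each $h_k$ has sprays over all of $X\times\mathbb C^k$.*

The most tempting further improvements of Theorem 1.2 are false.

**1.6 Theorem.** *(a) For every finite $k$ there is a map to $\mathbb C^2$ which has sprays and a $C^k$ section, but no holomorphic section.*

*(b) There is a map to $\mathbb C^*\times\mathbb C$ whose fibres are all affine spaces and which is a trivial bundle off a curve, but for which the conclusion of Theorem 1.2 fails.*

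*(c) The conclusion may also fail when every local holomorphic section, apart from the restrictions of a single global section, has dominating sprays.*

We do not treat singular bases or interpolation in Theorem 1.2. Both are allowed in our last result, which makes no assumption on $h$ over a subvariety.

**1.7 Theorem.** *Let $X\subset\mathbb C^\nu$ be a closed subvariety, $X_0\subset X$ a closed subvariety containing $X_{\rm sing}$, and $K\subset X$ a compact $\mathcal O(X)$-convex set. Let $h:Z\to X$ be a holomorphic map from a reduced space, and $Z_0\subset Z$ a closed subvariety. Assume that $Z\setminus Z_0\to X$ is a submersion over $X\setminus X_0$, and that it has sprays locally over $X\setminus(K\cup X_0)$.*

*Let $a_p$ $(p\in P)$ be a continuous family of sections that map $X\setminus X_0$ into $Z\setminus Z_0$. Assume that they are holomorphic on a fixed neighborhood of $K\cup X_0$, and on $X$ for $p$ in a nice set $P_0$. Then there is a homotopy of such families which satisfies (i)–(iii) of Theorem 1.4 and is fixed to any given finite order along $X_0$.*

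Section 2 outlines the proof. Sections 3 and 4 contain the linear and the nonlinear analysis, and Section 5 the gluing. Theorems 1.4 and 1.5 are proved in Section 6, Theorem 1.6 in Section 7, and Theorem 1.7 in Section 8.

## 2. Outline of the proof of the main theorem

For a submersion, the implicit function theorem writes every section near $f$ as $F(\eta)$, where $F$ is a dominating spray over $f$. For general $h$ the matrix $\partial_\eta F$ has variable rank, so inverting it costs domain or derivatives. We show that this loss is polynomial, uniformly for small $\eta$ (Section 3). Newton's method then lifts both holomorphic and smooth sections to $F$ (Section 4).

With Płoski's approximation theorem, this solves the problem near a point: we realize the formal deformation $g(x,s\bar x)$ of a smooth section $g$ by genuine sections.

The global step follows Cartan [Car], Gromov [Gro] and [FP]. We first glue across hyperplane slices and then add small convex caps. The composed sprays of [Gro] are not available here, and we replace them by a device of Kusakabe [Ku1] (Lemma 5.3).

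*Conventions.* A parameter space is $Y=P\times(\text{a cube})$, with points $q=(p,t)$. A *family* is a continuous map from $P$ to objects that are $C^\infty$ in $(t,x)$, with the $C^\infty$ topology. A family "near $C$" is defined on a neighborhood independent of $q$. Homotopies, and cutoff functions on $Y$, are families in this sense. Thus a homotopy $g^u$ near a compact set can be cut off by forming $g^{\chi(x)u}(x)$.

We embed $X$ as a closed submanifold of $\mathbb C^\nu$. The unit disc is $\mathbb D$, and $D_\delta=\{z\in D:\operatorname{dist}(z,bD)>\delta\}$. Norms are sup norms unless indicated.

## 3. Splitting complexes with polynomial bounds

A *complex* is a sequence of holomorphic matrices $d_j:E_j\to E_{j-1}$ $(j\ge1)$ with $d_jd_{j+1}=0$. It is *exact* if the sequence of sheaves is exact at all $E_j$ with $j\ge1$. Each argument involves only finitely many degrees.

Let $r_j$ be integers with $r_j+r_{j+1}=\dim E_j$. Let $J_j$ be the ideal generated by the products of an $r_j$-minor of $d_j$ and an $r_{j+1}$-minor of $d_{j+1}$. We say that $d$ has *type $\mu\geq 1$* at $0\in\mathbb C^n$ if, for suitable $r_j$ and linear coordinates, $J_j=(1)$ for $j>n$ and
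$$\mathfrak m^\mu\subset J_kJ_{k+1}\cdots J_n+(x_{k+1},\dots,x_n)\qquad(1\le k\le n).\tag{3.1}$$
By Nakayama's lemma this depends only on the $\mu$-jet of $d$. Every exact complex, convergent or formal, has a type. Indeed, if $r_j$ is the generic rank of $d_j$, then $J_j$ has height at least $j$ [BE], so (3.1) holds in generic coordinates for large $\mu$.

We say that $d$ *splits* in degree $j$ on $\Pi$, with bound $M$, if $d\sigma+\sigma'd=1$ on $H^\infty(\Pi,E_j)$ for linear operators of norm at most $M$. The next lemma is a quantitative form of Douady's privileged polydiscs [Dou]; compare also [Eis].

**3.1 Lemma.** *Let $d$ be a complex on a neighborhood $V$ of $0$, of type $\mu$ at $0$. There is an integer $c=c(n,\mu)$ with the following property. For every complex $d'$ close enough to $d$ on $V$, every $a$ near $0$ and every small $\rho$, the complex $d'$ splits with bound $\rho^{-c}$ on a polydisc $\Pi$ with $B(a,\rho^c)\subset\Pi\subset B(a,\rho/2)$. In particular $d$ is exact at $0$.*

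*Proof.* Let $\Delta_1\Delta_2\not\equiv0$ be one of the generators of $J_j(d')$. Cramer's rule gives matrices $\alpha,\beta$, polynomial in the entries of $d'$, such that $\pi_1=\beta d'_j/\Delta_1$ and $\pi_2=d'_{j+1}\alpha/\Delta_2$ are projections of ranks $r_j$ and $r_{j+1}$ where $\Delta_1\Delta_2\ne0$. At such points $\ker\pi_1=\operatorname{im}\pi_2$, so $1=\pi_1+\pi_2(1-\pi_1)$. Clearing denominators, we see that each $\varphi\in J_j(d')$ satisfies
$$\varphi=d'\alpha+\beta d'\quad\text{on }E_j,\tag{3.2}$$
with new matrices $\alpha,\beta$ bounded in terms of the coefficients expressing $\varphi$.

Fix $k$ and write $x''=(x_{k+1},\dots,x_n)$. By (3.1), $x_i^\mu\equiv\psi_i$ modulo $(x'')$ for $i\le k$, where $\psi_i\in J_k\cdots J_n$. Form $\psi_i'$ from $d'$ by the same expressions. Take a fixed polydisc whose last $n-k$ radii are very small. On it, $\psi_i'-x_i^\mu$ is so small that division by the monomials $x_i^\mu$ and a Neumann series give bounded decompositions
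$$u=\sum_{i\le k} u_i\psi_i'+\sum_I u_I(x'')x^I,\qquad I\in\{0,\dots,\mu-1\}^k.$$
Apply this to $u=x_kx^I$ and take the characteristic polynomial of the resulting matrix. We get a monic polynomial $\varphi_k$ in $x_k$, of degree $\mu^k$, whose coefficients are bounded functions of $x''$. It is a combination of the $\psi_i'$ with bounded coefficients. Thus (3.2) holds with uniform bounds for $\varphi_k$ when $j\ge k$, and for $\varphi=1$ when $j>n$.

Put $\rho_1=\rho/4n$ and $\rho_{k+1}=\rho_k^{\mu^n+1}$. Since $\varphi_k(\cdot,a'')$ has $\mu^k$ roots, its modulus is at least a constant times $\rho_k^{\mu^n}$ on some circle about $a_k$ with radius in $[\rho_k/2,\rho_k]$. This persists for $|x''-a''|\lesssim\rho_{k+1}$. These circles define $\Pi$. In the rest of the proof, all operators are bounded by powers of $1/\rho$ with exponents depending only on $n$ and $\mu$.

Let $R=H^\infty(\Pi)$ and $R_k=R/(\varphi_1,\dots,\varphi_k)R$. Let $q_k$ be the quotient operator of Weierstrass division by $\varphi_k$ in $x_k$. The operator
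$$\varpi=(1-\varphi_{k-1}q_{k-1})\cdots(1-\varphi_1q_1)$$
is a projection with kernel $(\varphi_1,\dots,\varphi_{k-1})R$, and it commutes with $\varphi_k$. Both facts hold because $\varphi_i$ is independent of $x_1,\dots,x_{i-1}$. Hence $q_k\varpi$ induces a left inverse $\lambda$ of $\varphi=\varphi_k$ on $R_{k-1}$.

We show by descending induction on $k$ that $d'$ splits over $R_k$ in all degrees $j>k$. For $k=n$ this is (3.2). Assume it for $k$, and let $j\ge k$. Lift the splitting in degree $j+1$ from $R_k$ to $R_{k-1}$, using the section induced by $1-\varphi\lambda$. This gives
$$1=d'\sigma+\sigma'd'+\varphi\tau,\qquad \sigma'\varphi=0,$$
where $\tau=\lambda(1-d'\sigma-\sigma'd')$. Insert this identity in front of $\alpha$ in (3.2), and use $d'\alpha=\varphi-\beta d'$. We obtain $\varphi=\varphi\, d'\tau\alpha+(1-d'\sigma')\beta d'$. Applying $\lambda$ gives a splitting in degree $j$ over $R_{k-1}$. The case $k=0$ is the lemma. ♠

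Splittings are stable. If $d\sigma+\sigma'd=1$ and $d+e$ is a complex with $e$ small, then direct multiplication shows that $d+e$ is split by
$$\sigma(1+e\sigma)^{-1}\quad\text{and}\quad(1+\sigma'e)^{-1}\sigma'.\tag{3.3}$$

From now on $d=d(x,\eta)$ depends holomorphically on $\eta\in\mathbb C^N$ near $0$. We substitute a holomorphic map $\eta(x,y)$, where $y\in\mathbb C^k$, subject to
$$|\partial_x^I\eta|\le\varepsilon\qquad(|I|\le c_0).\tag{3.4}$$
No condition is imposed on the $y$-derivatives. An operator depending on $\eta$ is *controlled at scale $\rho$* if it is a smooth function of $\eta$ in the sup norm, and if it and each of its derivatives in $\eta$ are bounded by some power of $1/\rho$.

**3.2 Lemma.** *Suppose that $d(x,0)$ has type $\mu$ at $0$, and put $c_0=c(n,\mu)+1$. There is an $\varepsilon>0$ with the following property. Let $\eta$ satisfy (3.4) on a ball of small radius $\rho$ about $(a,b)$, with $a$ near $0$. Then there are operators $\sigma,\sigma'$, controlled at scale $\rho$, from $H^\infty$ of this ball to $H^\infty$ of the concentric ball of radius $\rho^{c_0+1}$, such that $d\sigma+\sigma'd$ is the restriction. In particular $d(x,\eta(x,y))$ is exact.*

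*Proof.* Let $T$ be the Taylor polynomial of $\eta(\cdot,b)$ at $a$, of degree $c_0-1$. For small $\varepsilon$, Lemma 3.1 splits $d(x,T(x))$ on a polydisc $\Pi$ with bound $\rho^{1-c_0}$. For $x\in\Pi$ and $|y-b|<\rho^{c_0+1}$ we have $\eta-T=O(\rho^{c_0})$. So (3.3) gives a splitting of $d(x,\eta)$ which is holomorphic in $y$.

The same $\Pi$ and initial splitting serve for all polynomials within $\rho^{c_0}$ of $T$. Restrict the operators to the small ball, and average them with a partition of unity of mesh $\rho^{c_0}$ on the space of polynomials $T$. The result is controlled. ♠

**3.3 Proposition.** *Let $d(x,\eta)$ be a complex near $C\times\{0\}$, where $C\subset\mathbb C^n$ is compact, and let $d(x,0)$ be exact. There are a neighborhood $W_0$ of $C$, constants $c_0,\varepsilon$, and for each $k$ an exponent $c$, with the following property. Let $D\subset W_0\times\mathbb D^k$ be pseudoconvex, let $\delta$ be small, and let $\eta$ satisfy (3.4) on $D$. Then there is an operator $\sigma(\eta):H^\infty(D,E_1)\to H^\infty(D_\delta,E_2)$, controlled at scale $\delta$, with*
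$$|\sigma u|\le\delta^{-c}|u|,\qquad |u-d_2\sigma u|\le\delta^{-c}|d_1u|.$$
*If $C$ is a point, then $c_0$ depends only on $n$ and the type.*

*Proof.* Finitely many applications of Lemma 3.2 determine $W_0$, $c_0$ and $\varepsilon$. We use bounded holomorphic alternating cochains on coverings by balls of radius $\rho$. The centres are the points of $D_{\delta'}$ in a lattice whose mesh is a small fixed multiple of $\rho$. These coverings have bounded multiplicity. We start with $\rho=\delta^2$ and $\delta'=\delta/2$.

Two linear operations are controlled at scale $\delta$, at the cost of replacing $\rho$ by a power of $\rho$ and increasing $\delta'$ by $O(\rho)$.

The first is to apply Lemma 3.2 to each component of a cochain, after refining the covering.

The second is to write a cocycle of positive degree as a coboundary. This is cohomology with bounds, as in [Hör, Proposition 7.6.1]. One uses a partition of unity and the $L^2$ solution of $\bar\partial$ on the intersections of the balls with $D_{\delta'+2\rho}$, which are pseudoconvex, and then refines the covering to recover sup norms.

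We claim that *if $v$ is a cochain with values in $E_j$, $j\ge1$, and $dv$ is a cocycle, then a bounded number of these operations yields a cocycle $v'$ with $dv'=dv$.* This is trivial in degrees beyond the multiplicity, and we use descending induction on the degree. Since $d\check\delta v=0$, the first operation gives $\check\delta v=dw$. By induction we may take $w$ to be a cocycle, so $w=\check\delta w'$ by the second operation. Put $v'=v-dw'$.

Let $\sigma_i,\sigma_i'$ be the local splittings. The claim, applied to $(\sigma_i'du)$, gives a global $v$ with $dv=du$ which is bounded by a power of $1/\delta$ times $|du|$. Applied to $(\sigma_i(u-v))$, it gives a global $\zeta$ with $d\zeta=u-v$. Put $\sigma u=\zeta$. ♠

## 4. Lifting sections to sprays

Let $F$ be a dominating local spray over $f$ near a Stein compactum $C$. In this section we may assume that $X$ is a domain in $\mathbb C^n$, by pulling everything back under a holomorphic retraction onto a neighborhood of $C$ in $X$.

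The graph of $f$ over a Stein domain has a Stein neighborhood [Siu]. By Cartan's theorems, a neighborhood of $f(C)$ in $Z$ is therefore of the form $\{Q(x,w)=0\}$. Put
$$d_1=\partial_wQ(x,F(x,\eta)),\qquad d_2=\partial_\eta F(x,\eta).$$
Then $d_1d_2=0$, and domination says that this pair is exact at $\eta=0$. So all relations of $d_1(x,0)$ extend in $\eta$, which means that $\operatorname{coker}d_1$ is flat over the $\eta$-space along $C\times\{0\}$. Consequently any continuation of $d_1(x,0),d_2(x,0)$ to an exact complex extends to a complex $d(x,\eta)$. Let $W_0,c_0,\varepsilon,c,\sigma$ be given by Proposition 3.3.

**4.1 Lemma.** *Let $L\ge4c+c_0+4$ and $\delta_j=\delta^{(3/2)^j}$, with $\delta$ small. Let $D^j\subset W_0\times\mathbb D^k$ be pseudoconvex domains with $D^{j+1}\subset(D^j)_{2\delta_j}$. Let $\eta_0$ satisfy (3.4) on $D^0$ with $\varepsilon/2$ in place of $\varepsilon$. Let $g_j:D^j\to\mathbb C^m$ be holomorphic, with*
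$$|g_0-F(\eta_0)|\le\delta^L,\qquad \omega_j:=|Q(x,g_j)|+|g_{j+1}-g_j|\le\delta_j^{2L},$$
*and $\omega_j=O(\delta_j^M)$ for every $M$. Then the iteration*
$$\eta_{j+1}=\eta_j+\sigma(\eta_j)\big(g_j-F(\eta_j)\big),$$
*with $\sigma$ taken at scale $\delta_j$, is well defined, and $|\eta_{j+1}-\eta_j|\le\delta_j^{L-c}$. Moreover $\eta_{j+1}-\eta_j$ and $g_j-F(\eta_j)$ are $O(\delta_j^M)$ for every $M$.*

*For families in which each $t$-derivative of $g_j$ is bounded uniformly in $j$, the last assertion also holds for all $t$-derivatives.*

*Proof.* Put $u_j=g_j-F(\eta_j)$ and $e_j=|u_j|$. Taylor's formula for $Q$ gives $|d_1u_j|\le\omega_j+O(e_j^2)$. Taylor's formula for $F$ then gives
$$e_{j+1}\le\delta_j^{-2c-1}(e_j^2+\omega_j).\tag{4.1}$$
Inductively $e_j\le\delta_j^L$, and Cauchy's estimates show that (3.4) persists. If $e_j=O(\delta_j^M)$ with $M\ge L$, then (4.1) gives $e_j=O(\delta_j^{M+1})$. This proves the rapid decay.

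Differentiate the iteration $i$ times in $t$. Since $\sigma$ is controlled, $\partial_t^i\eta_j$ enters linearly, and all coefficients are bounded by powers of $1/\delta_j$ and of the lower derivatives. Induction on $i$ gives $|\partial_t^i\eta_j|=O(\delta_j^{-c_i})$ for some exponents $c_i$. Interpolation with the rapid decay in the sup norm proves the last statement. ♠

**4.2 Proposition.** *Let $F_q$ be a family of dominating local sprays near a Stein compactum $C$. Let $W$ be a small neighborhood of $C$, let $k\ge0$, and let $\theta<1$. There are a neighborhood $W'$ of $C$ and constants $\varepsilon',M$ with the following property.*

*Let $\eta_q(x,y)\in\mathbb C^N$ and $g_q(x,y)\in h^{-1}(x)$ be holomorphic families on $W\times\mathbb D^k$, with $|\eta_q|<\varepsilon'$ and $e_q:=\sup\operatorname{dist}(g_q,F_q(\eta_q))<\varepsilon'$. Then there is a holomorphic family $\eta'_q$ on $W'\times\theta\mathbb D^k$ with*
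$$F_q(\eta_q')=g_q,\qquad|\eta_q'-\eta_q|\le Me_q.$$
*This estimate also holds separately on each slice $y_i=\dots=y_k=0$. The local sprays $F_q(\eta_q+\cdot)$ are dominating near $C$.*

We call $\eta'$ the *lift of $g$ starting from $\eta$*. The proof shows that it depends only on $q,\eta_q,g_q$, and only on $\eta_q,g_q$ if there is a single spray $F$.

*Proof.* First consider a single $F$. In place of $|\eta|<\varepsilon'$ assume only (3.4) with $\varepsilon/4$, a condition independent of the size of $W$. Domination follows from Lemma 3.2.

Apply Lemma 4.1 with $g_j=g$, on the interior parallel sets of a pseudoconvex product domain. Here $\omega_j=0$, so (4.1) gives the linear estimate.

To obtain the slice estimates, add the variables $y_i$ one at a time. Extend the correction already found independently of $y_i$. The remaining error $u$ is then divisible by $y_i$. In the iteration use $y_i\sigma(u/y_i)$ instead of $\sigma u$. This changes only the constants and leaves the previous slice untouched.

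Now consider a family. For $q$ near a given $q_0$, the first case gives $F_q(x,\eta)=F_{q_0}(x,\Phi_q(x,\eta))$, where $\Phi_q(x,\cdot)$ is close to the identity on a fixed ball. Conjugating by $\Phi_q$ proves the proposition for these $q$.

Cover $Y$ by finitely many such sets. Choose cutoff functions $\chi_i$ supported in them, so that the sets $\{\chi_i=1\}$ still cover $Y$. Successively replace $\eta$ by $\eta+\chi_i(\eta'-\eta)$, where $\eta'$ is the lift over the $i$-th set starting from the current $\eta$. Nothing changes at parameters where the equation already holds. ♠

We turn to smooth sections. Here $C=\{0\}$ and $B_\rho=B(0,\rho)$.

**4.3 Proposition.** *For every $l$ there is an $M$ with the following property. Let $\eta_q$ be a family of polynomials in $(x,\bar x)$, of bounded degree, with $|\partial_x^I\eta_q(0)|<\varepsilon/4$ for $|I|\le c_0$. If $\rho$ is small, then every family of smooth sections with*
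$$\|g_q-F(\eta_q)\|_{C^M(B_{2\rho})}\le\rho^M$$
*has the form $g_q=F(\eta'_q)$ on $B_\rho$, for a smooth family with $\|\eta'_q-\eta_q\|_{C^l}\le\rho^l$. If the families $g$ and $\eta$ are holomorphic, we can take $\eta'$ holomorphic.*

*Proof.* Take $L\ge4c+c_0+2l+4$ and $M=2L+1$, and let $\delta$ be a small fixed multiple of $\rho$. In the holomorphic case, apply Lemma 4.1 on balls with $g_j=g$.

In the smooth case we use Moser's analytic smoothing; see [Zeh]. Regard $\mathbb C^n$ as the real subspace $y=\bar x$ of $\mathbb C^{2n}$. Let $v$ be $g-F(\eta)$ multiplied by a cutoff function of scale $\rho$ which equals $1$ on $B_{3\rho/2}$. Then $\|v\|_{C^M}=O(1)$.

Let $v_j$ be the convolution of $v$, at scale $\delta_j$, with a kernel whose Fourier transform is a test function equal to $1$ near $0$. This is an entire function. On a complex ball of radius $O(\delta_j)$ about a real point, it differs from the Taylor polynomial of $v$ of degree $i-1$ by $O(\delta_j^i\|v\|_{C^i})$, for every $i$.

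Let $D^j$ be convex tubes, of width a fixed multiple of $\delta_j$, over real balls decreasing from $B_{3\rho/2}$ and containing $B_{5\rho/4}$. Put $g_j=F(\eta)+v_j$. Since $Q(x,g)=0$, comparison with the Taylor polynomials of $g$ gives $\omega_j=O(\delta_j^i)$ for every $i$. For $i=M$ the constant is independent of $\rho$. Also $|g_0-F(\eta)|=O(\rho^M)$.

So Lemma 4.1 applies. By Cauchy's estimates, the $\eta_j$ converge on $B_\rho$ with all derivatives, and their limit has the stated properties. ♠

We need the following theorem of Płoski [Pło]. *Every formal solution of a system of convergent equations in the variables $x$ is obtained from a convergent solution, depending on extra variables $z$, by substituting formal series $z=\hat z(x)$ without constant term.*

**4.4 Lemma.** *Let $h$ be unobstructed, and let $g$ be a smooth section near $0$ with Taylor series $\hat g(x,\bar x)$. There are a dominating local spray $F$ at $0$ and a formal series $\hat\eta(x,y)$ such that $\hat g=F(\hat\eta)$ and $\hat\eta(x,0)$ has order greater than the constant $c_0$ of $F$.*

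*Proof.* Complete $\partial_wQ(x,\hat g(x,0))$ to a finite exact complex $\hat d$ over $\mathbb C[[x]]$, and let $\mu$ be its type. Consider the following system in the variables $(x,y)$, with unknowns $w$, $u_i$ and $d_j$ $(j\ge2)$:
$$Q(x,w)=0,\qquad\partial_wQ(x,w)\,d_2=\sum y_iu_i,\qquad d_jd_{j+1}=0.$$
It has a formal solution with $w=\hat g$ and $d_j=\hat d_j$. Let $w(x,y,z)$, $d_j(x,y,z)$ and $\hat z(x,y)$ be given by Płoski's theorem.

Let $z^*(x)$ be the Taylor polynomial of $\hat z(x,0)$ of degree $\max(\mu,c(n,\mu)+1)$. Substituting $y=0$ and $z=z^*(x)$, we get a holomorphic section $f$ and a convergent complex $d$ with $d_1=\partial_wQ(x,f)$. This complex has the same $\mu$-jet as $\hat d$. So it has type $\mu$, and it is exact by Lemma 3.1.

Since $h$ is unobstructed, there is a local spray $F$ over $f$ with $\partial_\eta F(x,0)=d_2$. It is dominating, and $c_0=c(n,\mu)+1$. Proposition 4.2, after rescaling $(y,z)$, gives
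$$w(x,y,z^*(x)+z)=F(x,\phi(x,y,z)),\qquad\phi(x,0,0)=0.$$
Put $\hat\eta=\phi(x,y,\hat z-z^*)$. ♠

Fix a closed set $Y_0\subset Y$. Consider a family of smooth sections near a compact set $S$ which is holomorphic for $q$ near $Y_0$. Call it *solvable* near $S$ if it can be deformed near $S$ to a holomorphic family, by a homotopy that is fixed for $q$ near $Y_0$. Call $S$ *good* if all such families are solvable, for all pairs $(Y,Y_0)$.

**4.5 Proposition.** *If $h$ is unobstructed, then every point is good.*

*Proof.* Let $g_q$ be a family near $0$. Given $q_0$, apply Lemma 4.4 to $g_{q_0}$ and truncate $\hat\eta$ at a high degree. The hypothesis of Proposition 4.3 then holds on some small ball for all $q$ near $q_0$. We obtain a finite covering of $Y$ by open sets $Y_i$ on which $g_q=F_i(\eta_{i,q})$ near $0$, where the $x$-derivatives of $\eta_{i,q}$ at $0$ satisfy the bound in Proposition 4.3.

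Let $\vartheta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Let $\eta_{i,q,s}$ be the Taylor polynomial of $\eta_{i,q}$ of high degree $m$, with $\bar x$ replaced by $\vartheta(s)\bar x$. The *models* $F_i(\eta_{i,q,s})$ have the $m$-jet of $\hat g_q(x,\vartheta(s)\bar x)$, whatever $i$ is. They are holomorphic for $s$ near $0$. They have the same $m$-jet as $g_q$ if $s$ is near $1$ or $q$ is near $Y_0$. Call a family on a ball of radius comparable to $\rho$ *$l$-close* if it differs from the models by $O(\rho^l)$ in $C^l$.

Suppose that $G$ is a family defined for $(q,s)$ near a compact set $Y'$, and that it is $l'$-close with $l'$ large in terms of $l$. For $q\in Y_i$, Proposition 4.3 gives $G=F_i(\eta')$ on a smaller ball. Let $\chi(q,s)$ equal $1$ near $Y'$ and be supported where $G$ is defined. Then
$$F_i\big(\chi\eta'+(1-\chi)\eta_{i,q,s}\big)$$
extends $G$, as an $l$-close family, from a smaller neighborhood of $Y'$ to all parameters with $q\in Y_i$. Shrink the $Y_i$ slightly and repeat this for each $i$. This extends $G$ to all parameters. The orders of closeness are chosen in reverse order, then $m$ is chosen, and finally $\rho$.

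Do this first with $s=0$ and holomorphic families, starting from $g_q$ for $q$ near $Y_0$. We get a holomorphic family $G_q$. Then do it with smooth families, starting from $G_q$ for $s$ near $0$, and from $g_q$ for $s$ near $1$ or $q$ near $Y_0$. The result is the required homotopy. ♠

## 5. Gluing holomorphic families

In this section $h$ is unobstructed and all families are holomorphic in $x$. The first lemma adapts the standard gluing of sprays [Fo2, Ch. 5].

**5.1 Lemma.** *Let $A,B$ be compact sets such that $A\cup B$ and $C=A\cap B$ are $\mathcal O(X)$-convex. Let $F_q$ be a family of dominating local sprays near $C$, and $W$ a small neighborhood of $C$. There are $\varepsilon,M>0$ with the following property.*

*Let $0<r<\varepsilon$. Let $\mathcal A_q(x,y)$ and $\mathcal B_q(x,y)$, for $y\in r\mathbb D^N$, be families of sections near $A$ and near $B$ respectively. Assume that both are defined and $\varepsilon r$-close to $F_q$ on $W\times r\mathbb D^N$. Then there are families $\alpha$ near $A$ and $\beta$ near $B$ such that $\mathcal A(\alpha)=\mathcal B(\beta)$ near $C$ and*
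$$|\alpha_q|+|\beta_q|\le M\sup_W\operatorname{dist}(\mathcal A_q(\cdot,0),\mathcal B_q(\cdot,0)).$$
*If $\mathcal A,\mathcal B$ depend holomorphically on $\tau$ in a polydisc, then so do $\alpha,\beta$ on a slightly smaller one. The estimate then also holds separately at $\tau=0$.*

*Proof.* By Proposition 4.2, write $\mathcal A=F(y+\gamma_1)$, starting from $y$. Then write $\mathcal B=F(y+\gamma_2)$, starting from $y+\gamma_1$. We have $\gamma_i=O(\varepsilon r)$, and hence $\partial_y\gamma_i=O(\varepsilon)$ for $y\in\frac r4\mathbb D^N$. The slice estimates bound $(\gamma_2-\gamma_1)(\cdot,0)$ by the distance in the statement. Extend the $\gamma_i$ by a retraction to a neighborhood of $C$ in $\mathbb C^\nu$.

Choose open sets $U'\supset A$ and $V'\supset B$ in $\mathbb C^\nu$ whose intersection lies in this neighborhood. Let $\Omega\supset A\cup B$ be a small smoothly bounded sublevel set of a strongly plurisubharmonic exhaustion of $\mathbb C^\nu$. A partition of unity subordinate to $\{U',V'\}$ and the bounded linear solution of $\bar\partial$ on $\Omega$ give bounded operators
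$$\mathsf A:H^\infty(\Omega\cap U'\cap V')\to H^\infty(\Omega\cap U'),\qquad \mathsf B:H^\infty(\Omega\cap U'\cap V')\to H^\infty(\Omega\cap V')$$
with $\mathsf Av-\mathsf Bv=v$. Solve $v=\gamma_2(\mathsf Bv)-\gamma_1(\mathsf Av)$ by the contraction principle, and put $\alpha=\mathsf Av$ and $\beta=\mathsf Bv$. ♠

**5.2 Lemma.** *Every family $a_q$ of sections near a compact $\mathcal O(X)$-convex set $S$ has a family of dominating local sprays.*

*Proof.* First consider a single section $f$. Cut $S$ into small pieces by a grid of real hyperplanes in $\mathbb C^\nu$. The assertion holds on each piece. It therefore suffices to pass from $A$ and $B$ to $A\cup B$, where these sets lie on the two sides of a hyperplane.

Choose generators $v=(v_1,\dots,v_N)$ of $\mathcal T_f$ near $A\cup B$. After linear substitutions, the sprays $F_A$ and $F_B$ both have derivative $v$ at $0$. Apply Lemma 5.1 to $F_A(r'\tau+y)$ and $F_B(r'\tau+y)$, where $\tau\in\mathbb D^N$ and $r'\ll r\ll1$. The resulting $\alpha,\beta$ are $O(r'^2)$ and vanish at $\tau=0$. The glued map is a local spray over $f$ in the variable $\tau$. Its derivative is $v\cdot(r'+O(r'^2))$, so it dominates.

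For a family, Proposition 4.2 gives $a_q=F_i(\eta_{i,q})$ on finitely many sets covering $Y$, with $F_i(\eta_{i,q}+\cdot)$ dominating. Let $\chi_i$ be a subordinate partition of unity. Start with the constant spray. At step $i$, lift the spray constructed so far to $F_i(\eta')$, starting from $\eta_{i,q}$ and using small values of its variables. Then replace it by $F_i(\eta'+\chi_i(q)y_i)$, where $y_i$ is a new group of variables. ♠

Let $\ell$ be a complex affine function on $\mathbb C^\nu$. Write $S_{\le\kappa}=S\cap\{\operatorname{Re}\ell\le\kappa\}$, and similarly $S_{\ge\kappa}$. The idea of the next lemma is Kusakabe's [Ku1].

**5.3 Lemma.** *Let $S$ be compact and $\mathcal O(X)$-convex, and let $\kappa'<\kappa$. Let $b_q$ be a family of sections near $S$. Assume that $b_q=F(\eta_q)$ near $S_{\le\kappa}$, where $F$ is a spray and each $F(\eta_q+\cdot)$ is dominating. Let $\xi_q(x,\tau)\in\mathbb C^N$ be a holomorphic family near $S_{\le\kappa}\times\overline{\mathbb D}{}^k$.*

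*Then there is a holomorphic family of sections $b'_q(x,\tau)$ near $S\times\overline{\mathbb D}{}^k$ which is as close as desired to $F(\eta_q+\xi_q)$ on $S_{\le\kappa'}\times\overline{\mathbb D}{}^k$. Moreover, $b'_q(\cdot,0)=b_q$ whenever $\xi_q(\cdot,0)=0$.*

*Proof.* Put $A=S_{\ge\kappa}$ and $B=S_{\le\kappa}$. Let $\mathcal A_q$ be dominating local sprays over $b_q$ near $A$. By Proposition 4.2, $\mathcal A_q(y)=F(\eta_q+\psi_q(y))$ near $A\cap B$ for small $y$, with $\psi_q(0)=0$. By the Oka–Weil theorem and a partition of unity on $Y$, approximate $\psi$ by a family $\tilde\psi$ on $X\times\mathbb C^{N'}$ which vanishes at $y=0$.

Runge's theorem, applied to two disjoint rectangles, gives a polynomial $\phi$ such that $\phi(\ell)$ is close to $1$ on $S_{\le\kappa'}$ and close to $0$ on a fixed neighborhood of $A\cap B$. Glue $\mathcal A$ to
$$\mathcal B(y)=F\big(\eta+\phi(\ell)\xi+\tilde\psi(y)\big)$$
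by Lemma 5.1. The corrections $\alpha,\beta$ tend to zero as $\phi$ improves. They vanish at $\tau=0$ whenever $\xi_q(\cdot,0)=0$. ♠

Now let $S$ be compact and $\mathcal O(X)$-convex, and put $A=S_{\le0}$, $B=S_{\ge0}$ and $C=A\cap B$. A *triple* $(a,b,c)$ consists of families of sections $a$ near $A$ and $b$ near $B$, together with a homotopy $c_s$ near $C$ from $b$ to $a$.

**5.4 Proposition.** *Suppose that $h$ has sprays over a neighborhood $U$ of $C$. Then every holomorphic triple is homotopic, through holomorphic triples, to one in which $c_s$ is independent of $s$. The first component stays as close as desired to $a$ on $A$. The homotopy is fixed at every $q$ for which $c_{q,s}$ is already independent of $s$.*

*Proof.* Enlarge $S$ slightly to an $\mathcal O(X)$-convex compact neighborhood $S^0$. For small $\kappa>0$, the data are defined near $A^0=S^0_{\le\kappa}$, $B^0=S^0_{\ge-\kappa}$ and $M^0=A^0\cap B^0\subset U$.

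By Proposition 4.2, $Y\times[0,1]$ is covered by finitely many *patches* on which $c_{q,s}=F(\eta_{q,s})$ near $M^0$. Here $F$ is a spray depending on the patch, $F(\eta_{q,s}+\cdot)$ is dominating, and $\eta_{q,s}$ depends only on the section $c_{q,s}$.

We make finitely many moves, whose number is determined by the patches. Fix a sufficiently long decreasing sequence of sets of the same form as $A^0,B^0,M^0$, each in the interior of its predecessor. We pass to the next sets whenever we use Proposition 4.2 or Lemma 5.1 or 5.3, and we call the current slab $M$. The accuracies required in the moves are chosen in reverse order.

*Step 1: Moving $b$ along $c$.* Choose a partition of unity $\lambda_1,\dots,\lambda_J$ on $Y$, and put $\vartheta_i=\lambda_1+\dots+\lambda_i$. We require that, for each $i$, all $(q,s)$ with $q$ near $\operatorname{supp}\lambda_i$ and $\vartheta_{i-1}(q)\le s\le\vartheta_i(q)$ lie in one patch. To get this, repeat a fine partition of unity many times with equal small weights.

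Suppose that the current $b$ is close to $c_{q,\vartheta_{i-1}}$ on $M$. For $q$ near $\operatorname{supp}\lambda_i$, lift it to $F(\eta)$, starting from $\eta_{q,\vartheta_{i-1}}$. Apply Lemma 5.3 over the current enlargement of $B$, with
$$\xi_{q,u}=\eta_{q,\vartheta_{i-1}+u\lambda_i}-\eta_{q,\vartheta_{i-1}}\qquad(0\le u\le1).$$
This gives a homotopy of $b$ which is close to $c_{q,\vartheta_{i-1}+u\lambda_i}$ on $M$. It is fixed where $\lambda_i=0$, so it extends to all $q$. After $J$ moves, $b$ is as close as desired to $a$ on $M$.

*Step 2: Gluing.* Let $\mathcal A_q$ be dominating local sprays over $a_q$ near $A^0$. The patches at $s=1$ cover $Y$. On each of them, Proposition 4.2 gives
$$\mathcal A_q(y)=F(\eta_{q,1}+\psi_q(y))\quad\text{near }M^0$$
for small $y$, with $\psi_q(0)=0$. Choose cutoff functions $\chi_i$ in these patches such that the sets $\{\chi_i=1\}$ cover $Y$.

Suppose that the current first component is $\mathcal A(\zeta)$ with $\zeta$ very small, and that the current $b$ is very close to it on $M$. On the $i$-th patch, lift these two families to $\eta^a$ and $\eta^b$, both starting from $\eta_{q,1}$. Apply Lemma 5.3 to $b=F(\eta^b)$ with
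$$\xi=u(\eta^a-\eta^b)+\psi_q(\tau),$$
where $\tau$ ranges over a small polydisc fixed in advance. We get families $b'_u(\tau)$ near $B$.

Both $b'_1(y)$ and $\mathcal A(\zeta+y)$ are close to $\mathcal A(y)$ on $M$. So Lemma 5.1 gives small $\alpha,\beta$ with $\mathcal A(\zeta+\alpha)=b_1'(\beta)$ near $M$. Move the pair along
$$\big(\mathcal A(\zeta+u\alpha),\ b'_u(u\beta)\big),\qquad0\le u\le\chi_i(q).$$
Afterwards the two components agree near $M$ wherever $\chi_i=1$. If they agreed at $q$ before the move, then $\eta^a=\eta^b$ and $b'_u(0)=b$. Hence $\alpha=\beta=0$ and nothing moves. After the last move they agree for all $q$.

*Step 3: The third component.* We have obtained homotopies $a^u$ and $b^u$ with $a^1=b^1$ near $C$. Near $C$, the family $a^u$ is close to $c_1$ and $b^u$ is close to $c_{\vartheta}$, where $\vartheta=\vartheta(q,u)$ runs from $0$ to $1$.

Let $G_{q,s}$ be dominating local sprays over $c_{q,s}$, fixed at the outset. Lifting from $0$, write $b^u=G_{q,\vartheta}(\beta^u)$ and $a^u=G_{q,1}(\alpha^u)$. Then $\alpha^0=\beta^0=0$ and $\alpha^1=\beta^1$. Put
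$$c^u_s=G_{q,(1-s)\vartheta+s}\big((1-s)\beta^u+s\alpha^u\big).$$
This is the required homotopy of triples. If $c_{q,s}$ is independent of $s$, then every move is trivial at $q$ and $\alpha^u=\beta^u=0$. ♠

## 6. Proof of Theorems 1.4 and 1.5

**6.1 Lemma.** *Let $S,A,B,C$ be as in Proposition 5.4, and let $C$ be good. Let $g$ be a smooth family near $S$ which is holomorphic for $q$ near $Y_0$. If $g$ is holomorphic near $A$ and solvable near $B$, then it is solvable near $S$. The homotopy can be chosen holomorphic near $A$ and as close as desired to $g$ on $A$.*

*Proof.* Let $g^u$ be a homotopy near $B$ from $g$ to a holomorphic family $b$, constant for $u$ near $0$ and $1$. The smooth triples $(g,g^u,g^{(1-s)u})$ join the constant triple of $g$ to $(g,b,g^{1-s})$.

Since $C$ is good, we can deform the path $g^{1-s}$ to a holomorphic path, keeping it fixed for $s$ near $0$ and $1$ and for $q$ near $Y_0$. Proposition 5.4 then deforms the triple to a constant holomorphic one.

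All these triples $(a,b,c)$ are defined on common neighborhoods. Let $W$ be the neighborhood of $C$. Choose a smooth function $\chi:X\to[0,1]$ equal to $1$ near $A$ and to $0$ near $B\setminus W$. A triple defines a section near $S$, equal to $c_{\chi(x)}(x)$ on $W$, to $a$ near $A$, and to $b$ near $B\setminus W$. This turns our homotopy of triples into the required homotopy of sections. ♠

**6.2 Lemma.** *If $h$ has sprays over $U$, then every compact $\mathcal O(X)$-convex set $S\subset U$ is good.*

*Proof.* We use induction on the number of real coordinates of $\mathbb C^\nu$ that are nonconstant on $S$. If there are none, apply Proposition 4.5.

Otherwise slice $S$ by the level sets of one such coordinate. The slices are good by induction. A given family is therefore solvable near each slice, and hence near each member of a subdivision of $S$ into thin slabs. Add these slabs one at a time by Lemma 6.1, cutting off each homotopy so that it is defined near $S$. Solvability near the remaining slabs is preserved, because it is invariant under homotopies fixed near $Y_0$. ♠

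*Proof of Theorem 1.4.* Use the deformation retraction onto $P_0$, cut off close to $P_0$, to make $a_p$ holomorphic for $p$ near $P_0$. This moves the family arbitrarily little on $K$.

Let $\Gamma_R$ be the closed ball of radius $R$ in $\mathbb C^\nu$. Since $K$ is $\mathcal O(X)$-convex, we can rescale the embedding of $X$ and add functions to it so that $K\subset\operatorname{int}\Gamma_1$ and the family is holomorphic near $X\cap\Gamma_1$.

Choose radii $1=R_1<R_2<\dots\to\infty$ such that every subset of $X\cap(\Gamma_{R_{j+1}}\setminus\operatorname{int}\Gamma_{R_j})$ of diameter at most $2(R_{j+1}^2-R_j^2)^{1/2}$ lies in an open set over which $h$ has sprays.

Suppose that the family is holomorphic near $X\cap\Gamma_{R_j}$. Cut $\Gamma_{R_{j+1}}$ successively by finitely many hyperplanes tangent to $\Gamma_{R_j}$, until the remaining part of $X$ lies in the set where the family is holomorphic. Each removed cap meets $X$ in a set of the small diameter above. By Lemma 6.2, this set and its base are good. Restore the caps in reverse order by Lemma 6.1, and extend the homotopies to $X$ by cutting off.

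We obtain a homotopy, fixed for $p$ near $P_0$, to a family that is holomorphic near $X\cap\Gamma_{R_{j+1}}$. It is holomorphic near $X\cap\Gamma_{R_j}$ and arbitrarily small on that set. Choose these errors summable in a complete metric on $Z$, and run the $j$-th homotopy during the time $[1-2^{1-j},1-2^{-j}]$. The limit at time $1$ is holomorphic. Cauchy's estimates give continuity there in the $C^\infty$ topology. ♠

*Proof of Theorem 1.5.* Theorem 1.4 gives (a)⇒(b), and (c)⇒(a) is trivial.

Assume (b), and let $f$ be a section of $h_k$ near a Stein compactum $C$. Choose a Stein neighborhood $W$ of $C$ on which $f$ is defined, and replace $C$ by its $\mathcal O(W)$-hull. Lemma 5.2 gives a dominating local spray $F$. After shrinking $W$, extend $F$ to a smooth section over $W\times\mathbb C^N$ by composing with a smooth map of $\mathbb C^N$ into a small ball which is the identity near $0$.

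By (b), we can approximate $F$ near $C\times\{0\}$ by a holomorphic section $F'$ over $W\times\mathbb C^N$. Proposition 4.2 gives $F'(y)=F(y+\gamma(y))$ with $\gamma$ small. Solve $y_0+\gamma(y_0)=0$ for $y_0=y_0(x)$ near $C$. Then $F'(y_0+\cdot)$ is a dominating spray over $f$. This proves (c). ♠

## 7. Proof of Theorem 1.6

(a) Let $Z$ be defined by $x_1^mu_1+x_2^mu_2=(x_1x_2)^{m-1}$. Like every linear system it has sprays, obtained by adding solutions of the homogeneous equation. There is no holomorphic solution at $0$. However,
$$u_i=\frac{(x_1x_2)^{m-1}\,\bar x_i^{\,m}}{|x_1|^{2m}+|x_2|^{2m}}$$
is a solution. It is homogeneous of degree $m-2$, and hence of class $C^{m-3}$.

(b) Over $\mathbb C^*\times\mathbb C$, with coordinates $(z,t)$, define $Z$ by
$$u_1^2=tv_1,\qquad u_2^2=tv_2,\qquad u_1u_2(u_1-t)-t^3=t^4v_3.$$
Over $t\ne0$ this is a trivial $\mathbb C^2$-bundle, and the reduced fibres over $t=0$ are $\mathbb C^3$.

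For a smooth section, Taylor expansion in $(t,\bar t)$ gives $u_i=a_i(z)t+O(|t|^2)$ with $a_1a_2(a_1-1)=1$. Thus $a_1$ maps $\mathbb C^*$ to $\mathbb C\setminus\{0,1\}$, and it depends continuously on the section. For a holomorphic section it is constant, by Picard's theorem.

On the other hand, take $a_1=z/(2|z|)$, $a_2=1/(a_1(a_1-1))$, $u_i=ta_i$, $v_i=ta_i^2$ and $v_3=0$. This is a smooth section whose $a_1$ is not null-homotopic.

(c) Let $\Sigma$ be a nodal plane cubic and $Z=\mathbb C^*\times\Sigma$. Every holomorphic map from a connected manifold to $\Sigma$ lifts to the normalization $\mathbb P^1$. Unless the map is the constant at the node, $\mathcal T_f$ is the pullback of $T\mathbb P^1$, and the action of $SL_2(\mathbb C)$ on $\mathbb P^1$ gives dominating sprays.

Since they lift to $\mathbb P^1$, all holomorphic maps $\mathbb C^*\to\Sigma$ are trivial on fundamental groups. Now join the two preimages of the node by a smooth path that is constant near its ends. Its image is an essential smooth loop in $\Sigma$, and this gives a smooth map $\mathbb C^*\to\Sigma$ that is nontrivial on fundamental groups. ♠

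## 8. Interpolation: proof of Theorem 1.7

As in Section 6, we make the family holomorphic for $p$ near $P_0$. The usual smoothing of sections of a submersion then makes it smooth over $X\setminus X_0$, without changing it near $K\cup X_0$.

It suffices to deform the family to one that is holomorphic near $L\cup X_0$, for a given compact $\mathcal O(X)$-convex set $L\supset K$, subject to the other conditions in the theorem. We can then exhaust $X$ and pass to the limit. Sufficiently close approximation on compact subsets of $X\setminus X_0$ keeps the limit out of $Z_0$ there.

The set $K\cup(X_0\cap L)$ is $\mathcal O(X)$-convex. Use it in place of $K$ in the proof of Theorem 1.4, and intersect all the convex sets with $L$. The caps $B$ then miss $X_0$, so everything done near $B$ applies to the submersion $Z\setminus Z_0\to X$.

The large set $A$ enters only in Step 2 of Proposition 5.4, through the sprays $\mathcal A_p$ and the corrections $\alpha$. There the parameter space is $P$, and domination is needed only on $M^0$. The next two lemmas provide these objects near $A^0\cup X_0$. We use the standard fact that the union of a compact $\mathcal O(X)$-convex set and a closed subvariety has a basis of Stein neighborhoods [Fo2, Theorem 3.2.1].

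**8.1 Lemma.** *Let $a_p$ be holomorphic on a Stein neighborhood $U$ of $A^0\cup X_0$. There is a family of local sprays $\mathcal A_p$ over $a_p$, defined near $(A^0\times\{0\})\cup(X_0\times\mathbb C^N)$ and dominating on $M^0$. Their members avoid $Z_0$ over $X\setminus X_0$ and agree with $a_p$ to a given order along $X_0$.*

*Proof.* We first construct Stein neighborhoods of the graphs which vary continuously with $p$, following Demailly [Dem]. Choose a locally finite partition of unity $\chi_i(p,x)$ on $P\times U$, smooth in $x$. Choose it so fine that there are local embeddings $(h,w_i)$ of $Z$ near the points $a_p(x)$ with $(p,x)\in\operatorname{supp}\chi_i$. Put
$$G_i(z)=w_i(z)-w_i(a_p(h(z))),\qquad \varrho_p(z)=\sum_i\chi_i(p,h(z))^2|G_i(z)|^2.$$
These are defined on a closed neighborhood $\mathcal N$ of the graph of $a$ which is proper over $P\times U$. On it the $|G_i|$ are locally comparable to each other.

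The form $dd^c\log\varrho_p$ is bounded below by $\sum_i\varrho_p^{-1}|G_i|^2\chi_i^2\,dd^c\log\chi_i^2$, which is a locally bounded form in the base directions. Let $\phi$ be a rapidly growing strongly plurisubharmonic exhaustion of $U$. Then $v_p=\log\varrho_p+\phi\circ h$ is plurisubharmonic, and positive on $b\mathcal N$. The function $e^{v_p}+\phi\circ h$ is strongly plurisubharmonic, because the $(h,G_i)$ are local embeddings. By Narasimhan's solution of the Levi problem [Nar], $\Omega_p=\{v_p<0\}$ is Stein, and the compact sets
$$T_{p,j}=\{v_p\le-1/j,\ \phi\circ h\le j\}$$
are $\mathcal O(\Omega_p)$-convex.

Let $\mathcal V$ be the product of the ideal of $Z_0$ with the sheaf of vertical vector fields. It is coherent [Fo1, Lemma 2.3]. Theorem A and a partition of unity on $P$ give finitely many continuous families of sections of $\mathcal V$ near $T_{p,j+1}$, with $j$ large, which span the vertical tangent spaces along $a_p(M^0)$.

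For each $p_0$, approximate these sections on $T_{p_0,j+1}$ by sections over $\Omega_{p_0}$. For $p$ near $p_0$, the new sections are defined near $T_{p,j+2}$ and approximate the old ones on $T_{p,j}$. Patch them by a partition of unity on $P$, and iterate. In the limit we get continuous families of fields on the $\Omega_p$ which still span along $a_p(M^0)$.

Multiply these fields by finitely many functions on $X$ which vanish to high order on $X_0$ and have no other common zero. The composition of the flows of the resulting fields, applied to $a_p$, is $\mathcal A_p$. ♠

**8.2 Lemma.** *If $B\cap X_0=\emptyset$, then the map $\alpha$ in Lemma 5.1 can be chosen holomorphic near $A\cup X_0$.*

*Proof.* It suffices to modify the operators $\mathsf A$ and $\mathsf B$. Choose $V'$ with $\overline{V'}\cap X_0=\emptyset$. Let $T\subset\overline\Omega$ be the polynomial hull of $A\cup B\cup\overline{\Omega\cap V'}$. A point of $b\Omega\setminus\overline{V'}$ does not belong to $T$, as one sees by increasing the defining function of $\Omega$ slightly near that point. Hence $T$ is disjoint from $X_0\setminus\Omega$.

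Choose a test function $\chi$ equal to $1$ near $T$ and to $0$ near $X_0\setminus\Omega$. Choose a pseudoconvex neighborhood $\Omega'$ of $T\cup X_0$ in $\mathbb C^\nu$ which meets $\operatorname{supp}d\chi$ only inside $\Omega\cap U'$.

Hörmander's theorem gives a solution of $\bar\partial u=(\mathsf Av)\bar\partial\chi$ on $\Omega'$ which depends linearly on $v$ and satisfies a weighted $L^2$ estimate. Since $u$ is holomorphic near $T$, it is bounded on $T$ by a constant times $|v|$. Replace $\mathsf Av$ by $\chi\mathsf Av-u$ and $\mathsf Bv$ by $\mathsf Bv-u$. Their difference is still $v$ on $\Omega\cap U'\cap V'$, and the first is holomorphic near $A\cup X_0$. ♠

With these two changes, the first component of every triple in Proposition 5.4 has the form $\mathcal A_p(\zeta)$. It is holomorphic near $A\cup X_0$, avoids $Z_0$ off $X_0$, and has the prescribed jet along $X_0$. In Lemma 6.1, and when extending the homotopies to $X$, take the cutoff functions equal to $1$ near $X_0$ as well. The induction over the caps then proves Theorem 1.7. ♠
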